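\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,enumerate}
\usepackage[margin=2.5cm, centering]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\tF}{\tilde{\mathcal{F}}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{main_theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Concrete representation of arbitrary $(F_4)$ filtrations]
{Concrete representation of arbitrary $(F_4)$ filtrations\\ and the Davis inequality}
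\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every biparameter $(F_4)$ filtration on a standard probability space is a factor of the canonical filtration on $[0,1]^{\NN_0^2}$. This removes the atomicity and finiteness assumptions from a theorem of Rzeszut and Trojan. We determine the lattices of indices for which such a representation always exists; with three parameters it fails on a space of five points. We also settle their conjecture on atomic approximation: it is true in $L^p$ for $p<\infty$, even with finite sub-$\sigma$-fields, and false in the uniform norm. Finally, we prove both sides of the Davis inequality for commuting filtrations with any number of parameters.
\end{abstract}

\maketitle

\section{Introduction}
Let $(\Omega,\calF,\PP)$ be a probability space, and let $T$ be a countable partially ordered set in which every set $[t]=\{s:s\leq t\}$ is finite. The main examples are $\NN_0^d$ and its finite boxes. A \emph{filtration} is an increasing family $(\calF_t:t\in T)$ of sub-$\sigma$-fields of $\calF$. We write $\EE_t=\EE(\,\cdot\mid\calF_t)$. If $T$ is a lattice, the filtration is called \emph{commuting} when
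\[
	\EE_s\EE_t=\EE_{s\wedge t},\qquad\text{for all } s,t\in T.
\]
With two parameters this is the condition $(F_4)$ of Cairoli and Walsh \cite{CW}. On a product of probability spaces indexed by $T$, the \emph{canonical} filtration consists of the $\sigma$-fields generated by the coordinates in $[t]$. We denote it by $(\calU_t:t\in T)$ when every factor is $[0,1]$ with Lebesgue measure.

Montgomery-Smith \cite{MS} proved that a one parameter martingale has the same joint distribution as some martingale on the canonical filtration. Rzeszut and Trojan \cite[Theorem 2]{RT} obtained the biparameter analogue for $(F_4)$ filtrations indexed by a finite rectangle on a \emph{discrete} probability space, by means of a single map serving all martingales. Their construction uses random functions between sets of atoms and does not apply to other spaces. The general case appears as an unproved hypothesis in \cite[Section 5]{Rz1}.

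We call $I\subset T$ a \emph{lower set} if $[t]\subset I$ for all $t\in I$, and we put $\calF_I=\bigvee_{t\in I}\calF_t$. A \emph{representation} of a filtration is a measure preserving map $\pi:[0,1]^T\to\Omega$ such that
\begin{equation}
	\label{eq:rep}
	\EE(g\circ\pi\mid\calU_I)=\EE(g\mid\calF_I)\circ\pi,
	\qquad\text{for all } g\in L^1(\Omega)\text{ and all lower sets } I.
\end{equation}
Such a map sends adapted families to adapted families and martingales to martingales, and it preserves joint distributions. It also respects the $\sigma$-fields $\calF_{i-1,j}\vee\calF_{i,j-1}$ used in \cite[Section 4]{RT}. Our first result is the following.

\begin{main_theorem}
	\label{thm:A}
	Let $T$ be $\NN_0^2$ or a finite rectangle, and let $(\calF_t:t\in T)$ satisfy $(F_4)$.
	\begin{enumerate}[(i)]
	\item If $(\Omega,\calF,\PP)$ is standard and $\calF=\calF_T$, then the filtration has a representation. Moreover, there are independent uniform random variables $(U_t:t\in T)$ on $\Omega\times[0,1]^T$ such that
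	\[
		\calF_t\otimes\calU_t=\sigma(U_s:s\leq t),\qquad\text{for all } t\in T.
	\]
	\item On an arbitrary probability space, every martingale with values in a separable Banach space has the same joint distribution as a martingale with respect to $(\calU_t:t\in T)$.
	\end{enumerate}
\end{main_theorem}

In fact, Theorem \ref{thm:char} characterizes the filtrations having a representation, for every $T$. The criterion is the directed Markov property from the theory of graphical models, see \cite{AP,KSC}. Once it is verified, the construction is the conditional quantile transform \cite{Ros,Rus}, whose use for one parameter filtrations is classical, see e.g. \cite{ES}.

The next theorem shows exactly how far Theorem \ref{thm:A} extends. Recall that $s$ is a \emph{lower cover} of $t$ if $s<t$ and nothing lies strictly between them.

\begin{main_theorem}
	\label{thm:B}
	For a lattice $T$ the following are equivalent.
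	\begin{enumerate}[(i)]
	\item Every element of $T$ has at most two lower covers.
	\item Every commuting filtration on a standard probability space with $\calF=\calF_T$ has a representation.
	\item Every real martingale with respect to a commuting filtration on a finite probability space has the same joint distribution as a martingale with respect to the canonical filtration of some product space.
	\end{enumerate}
	In particular, for $T=\NN_0^d$ these statements hold if and only if $d\leq2$.
\end{main_theorem}

Rzeszut and Trojan conjectured \cite[Conjecture 1.2]{RT} that for each martingale $(f_t)$ on an $(F_4)$ filtration indexed by a finite rectangle, there is an atomic $(F_4)$ filtration $(\calG_t)$ with $\|f_t-\EE(f_{N,M}\mid\calG_t)\|<\varepsilon$. The norm is not specified there, and their one parameter argument gives an almost sure bound. The answer turns out to depend on the norm.

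\begin{main_theorem}
	\label{thm:C}
	\leavevmode
	\begin{enumerate}[(i)]
	\item Let $(\calF_t)$ be an $(F_4)$ filtration indexed by $T=[(N,M)]$ on any probability space. Let $X$ be a separable Banach space, $1\leq p<\infty$, and let $(f_t)$ be a martingale in $L^p(X)$. For each $\varepsilon>0$ there is an $(F_4)$ filtration of finite $\sigma$-fields $\calG_t\subset\calF_t$ such that
	\[
		\big\|f_t-\EE(f_{N,M}\mid\calG_t)\big\|_{L^p(X)}<\varepsilon,\qquad\text{for all } t\in T.
	\]
	\item There is an $\RR^2$-valued martingale on an $(F_4)$ filtration indexed by $\{0,1\}^2$ for which no atomic $(F_4)$ filtration $(\calG_t)$, contained in $(\calF_t)$ or not, satisfies
	\begin{equation}
		\label{eq:unif}
		\big|f_t-\EE(f_{1,1}\mid\calG_t)\big|<\tfrac12\quad\text{almost surely},\qquad\text{for all } t\in\{0,1\}^2.
	\end{equation}
	\end{enumerate}
\end{main_theorem}

Let us turn to the problem which motivated \cite{RT}. For a martingale $f$ indexed by $\NN_0^d$, let $\Delta_tf$ be its mixed difference in all $d$ directions (see Section \ref{sec:davis}), and set
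\[
	f^*=\sup_t|f_t|,\qquad S(f)=\Big(\sum_t|\Delta_tf|^2\Big)^{\frac12}.
\]
Davis \cite{Dav} proved that $\EE f^*\simeq\EE S(f)$ for $d=1$. For $d=2$ the equivalence is known for regular filtrations and for strong martingales, see \cite{Br1,Br2,FI,We}. Recently, Rzeszut \cite{Rz1,Rz2} obtained $\EE f^*\lesssim\EE S(f)$ for all $(F_4)$ filtrations and left the opposite inequality open. He proposed an approach to it which presupposes an approximation as in Theorem \ref{thm:C}(i). We give a direct proof. It does not use a representation, so it also covers $d\geq3$, where none need exist.

\begin{main_theorem}
	\label{thm:D}
	For each $d\geq1$ there is $C_d>0$ such that for every commuting filtration indexed by $\NN_0^d$ and every martingale $f$ with values in a Hilbert space,
	\[
		C_d^{-1}\,\EE f^*\leq\EE S(f)\leq C_d\,\EE f^*.
	\]
\end{main_theorem}

\subsection*{Notation}
We put $\NN_0=\{0,1,2,\ldots\}$. All $\sigma$-fields are taken modulo null sets, and $\calF_\emptyset$ is trivial. A $\sigma$-field is \emph{separable} if it is generated by countably many sets, or equivalently by one real random variable. A probability space is \emph{standard} if it is a Polish space with a Borel measure; all its sub-$\sigma$-fields are then separable. Uniform variables are uniform on $[0,1]$.

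\section{Two parameter case}
\label{sec:rep}
In this section we prove Theorem \ref{thm:A}. Most of the argument works for any $T$. Set
\[
	\calF_t^-=\bigvee_{s<t}\calF_s,\qquad\calF_t^\circ=\bigvee_{s\not\geq t}\calF_s.
\]
In both cases $s$ runs over a lower set. We consider the condition
\begin{equation}
	\tag{$M$}
	\label{eq:M}
	\EE(g\mid\calF_t^\circ)=\EE(g\mid\calF_t^-),\qquad\text{for all } t\in T\text{ and } g\in L^1(\calF_t).
\end{equation}
It says that $\calF_t$ and $\calF_t^\circ$ are conditionally independent given $\calF_t^-$. Equivalently, $\EE_t$ maps $L^1(\calF_t^\circ)$ into $L^1(\calF_t^-)$. Canonical filtrations clearly satisfy \eqref{eq:M}. The proof of our first lemma is a gluing argument similar to \cite[Proposition 2.55]{CS}.

\begin{lemma}
	\label{lem:cover}
	If $T$ is a lattice in which every element has at most two lower covers, then every commuting filtration satisfies \eqref{eq:M}.
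\end{lemma}
\begin{proof}
	We show by induction on the cardinality of $[r]$ that
	\begin{equation}
		\label{eq:glue}
		\EE_tL^1(\calF_I)\subset L^1(\calF_{I\cap[t]}),\qquad\text{for all } t\leq r\text{ and all lower sets } I\subset[r].
	\end{equation}
	This is obvious if $t=r$ or $r\in I$. Otherwise, let $u$ and $v$ be the lower covers of $r$, possibly equal, with $t\leq u$. Then $I=(I\cap[u])\cup(I\cap[v])$. For $\alpha\in L^\infty(\calF_{I\cap[u]})$ and $\beta\in L^\infty(\calF_{I\cap[v]})$ we have
	\[
		\EE_u(\alpha\beta)=\alpha\,\EE_u\EE_v\beta=\alpha\,\EE_{u\wedge v}\beta,
	\]
	which is $\calF_{I\cap[u]}$-measurable by \eqref{eq:glue} for $v$. Such products span a dense subspace of $L^1(\calF_I)$, so $\EE_u$ maps $L^1(\calF_I)$ into $L^1(\calF_{I\cap[u]})$. Since $\EE_t=\EE_t\EE_u$, the claim follows from \eqref{eq:glue} for $u$.

	Now take $I=\{s\leq r:s\not\geq t\}$ with $r\geq t$. Then $\calF_{I\cap[t]}=\calF_t^-$. As $r$ varies, the $\sigma$-fields $\calF_I$ form a directed family generating $\calF_t^\circ$, which gives \eqref{eq:M}.
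\end{proof}

\begin{lemma}
	\label{lem:sep}
	Suppose that $(\calF_t)$ satisfies \eqref{eq:M} and that $\calA_t^0\subset\calF_t$ are separable $\sigma$-fields. Then there is a filtration of separable $\sigma$-fields $(\calA_t)$ satisfying \eqref{eq:M} with $\calA_t^0\subset\calA_t\subset\calF_t$.
\end{lemma}
\begin{proof}
	Suppose that separable $\calA^n_t\subset\calF_t$ have been chosen. Each space $L^1(\calA_t^n)$ is separable, and each $\calF_t^-$-measurable function is measurable with respect to countably many sets from $\bigcup_{s<t}\calF_s$. Hence there is a filtration of separable $\sigma$-fields with $\calA_t^n\subset\calA_t^{n+1}\subset\calF_t$ such that $\EE(g\mid\calF_t^-)$ is $\bigvee_{s<t}\calA_s^{n+1}$-measurable for all $t$ and $g\in L^1(\calA_t^n)$. Put $\calA_t=\bigvee_n\calA_t^n$. For $g\in L^1(\calA_t)$, the function $\EE(g\mid\calF_t^\circ)=\EE(g\mid\calF_t^-)$ is $\calA_t^-$-measurable. It therefore equals both $\EE(g\mid\calA_t^\circ)$ and $\EE(g\mid\calA_t^-)$.
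\end{proof}

We work on $\tilde\Omega=\Omega\times[0,1]^T$ with the filtration $\tF_t=\calF_t\otimes\calU_t$, and we denote the new coordinates by $V_t$. We need the following fact, see \cite[Proposition 2.1]{Rus}. If $Y$ has distribution function $F$, and $V$ is uniform and independent of $Y$, then $U=(1-V)F(Y-)+VF(Y)$ is uniform and $Y=\inf\{y:F(y)\geq U\}$ almost surely.

\begin{prop}
	\label{prop:U}
	If a filtration of separable $\sigma$-fields satisfies \eqref{eq:M}, then there are independent uniform variables $(U_t:t\in T)$ on $\tilde\Omega$ such that
	\begin{equation}
		\label{eq:sand}
		\calF_t\subset\sigma(U_s:s\leq t)\subset\tF_t,\qquad\text{for all } t\in T.
	\end{equation}
\end{prop}
\begin{proof}
	Let $Y_t$ be a real random variable generating $\calF_t$, and let $Y_{<t}=(Y_s:s<t)$. Let $F_t(Y_{<t},\cdot)$ be a regular conditional distribution function of $Y_t$ given $Y_{<t}$. Define
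	\begin{equation}
		\label{eq:U}
		U_t=(1-V_t)F_t(Y_{<t},Y_t-)+V_tF_t(Y_{<t},Y_t).
	\end{equation}
	This variable is $\tF_t$-measurable. By \eqref{eq:M}, conditionally on $\tF_t^\circ$ the variable $Y_t$ has distribution function $F_t(Y_{<t},\cdot)$, while $V_t$ is uniform and independent of it. Consequently, $U_t$ is uniform and independent of $\tF_t^\circ$, and
	\begin{equation}
		\label{eq:Y}
		Y_t=\inf\{y:F_t(Y_{<t},y)\geq U_t\}\quad\text{almost surely.}
	\end{equation}
	If $t$ is maximal in a finite set $J\subset T$, then $U_s$ is $\tF_t^\circ$-measurable for all other $s\in J$. Thus the variables $U_t$ are independent. The first inclusion in \eqref{eq:sand} follows from \eqref{eq:Y} by induction.
\end{proof}

For a lower set $I$ and $g\in L^1(\Omega)$ we have $\EE(g\mid\calF_I\otimes\calU_I)=\EE(g\mid\calF_I)$. Hence \eqref{eq:sand} implies
\begin{equation}
	\label{eq:inter}
	\EE(g\mid U_s:s\in I)=\EE(g\mid\calF_I).
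\end{equation}

\begin{theorem}
	\label{thm:char}
	For a filtration on a standard probability space with $\calF=\calF_T$ the following are equivalent.
	\begin{enumerate}[(a)]
	\item The condition \eqref{eq:M} holds.
	\item There are independent uniform variables $(U_t)$ with $\tF_t=\sigma(U_s:s\leq t)$ for all $t\in T$.
	\item The filtration has a representation.
	\end{enumerate}
\end{theorem}
\begin{proof}
	Assume (a). Testing on products $g(\omega)h(v)$ shows that $(\tF_t)$ also satisfies \eqref{eq:M}, so we may apply the construction \eqref{eq:U} to $(\tF_t)$ in place of $(\calF_t)$. A generator of $\tF_t$ determines $V_t$, which is uniform and independent of $\tF_t^-$. Its conditional distribution function is therefore almost surely continuous. Thus \eqref{eq:U} does not depend on the auxiliary variable, and $U_t$ is $\tF_t$-measurable. Together with the first inclusion in \eqref{eq:sand}, this gives (b).

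	Assume (b). Then \eqref{eq:sand} and \eqref{eq:inter} hold. The projection $\tilde\Omega\to\Omega$ is measurable with respect to $U=(U_t:t\in T)$. Since $\Omega$ is standard, it equals $\pi(U)$ almost surely for some Borel map $\pi$. As $U$ is distributed according to Lebesgue measure, $\pi$ is measure preserving and \eqref{eq:inter} becomes \eqref{eq:rep}.

	Finally, assume (c). If $g\in L^1(\calF_t)$, then $g\circ\pi$ is $\calU_t$-measurable, so
	\[
		\EE(g\mid\calF_t^\circ)\circ\pi=\EE(g\circ\pi\mid\calU_t^\circ)=\EE(g\circ\pi\mid\calU_t^-)=\EE(g\mid\calF_t^-)\circ\pi.\qedhere
	\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
	By Lemma \ref{lem:cover} the filtration satisfies \eqref{eq:M}, so (i) follows from Theorem \ref{thm:char}. For (ii), we apply Lemma \ref{lem:sep} with $\calA_t^0=\sigma(f_t)$. Since $(f_t)$ is a martingale with respect to $(\calA_t)$, we may assume that all $\calF_t$ are separable. By \eqref{eq:sand}, $f_t=\tilde f_t(U)$ for some $\calU_t$-measurable $\tilde f_t$. By \eqref{eq:inter}, $(\tilde f_t)$ is a martingale.
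\end{proof}

\section{Three and more parameters}
In this section we prove Theorem \ref{thm:B}. Lemma \ref{lem:cover} and Theorem \ref{thm:char} show that (i) implies (ii). To get (iii) from (ii), we pass to the space of atoms of $\calF_T$. It remains to disprove (iii) when some $r\in T$ has three distinct lower covers $t_1,t_2,t_3$.

Let $\xi_1,\xi_2,\xi_3$ be the coordinates on the five point space $\Omega\subset\{0,1\}^3$ with
\[
	\PP(111)=\tfrac4{25},\qquad\PP(100)=\PP(010)=\PP(001)=\tfrac6{25},\qquad\PP(000)=\tfrac3{25}.
\]
They are pairwise independent with mean $\theta=2/5$, and
\begin{equation}
	\label{eq:xi}
	\xi_1\xi_2=\xi_2\xi_3=\xi_1\xi_3=\xi_1\xi_2\xi_3.
\end{equation}
The analogous distribution with $\theta=1/n$ arises by comparing three independent colours, each uniform among $n$ choices. We are going to show that a canonical model forces $1/\theta$ to be an integer. Related rigidity phenomena for colour matching were studied by Renou and Beigi \cite{RB}.

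Let $\calF_s=\calF$ if $s\geq r$, let $\calF_s=\sigma(\xi_k)$ if $s\wedge r=t_k$, and let $\calF_s$ be trivial otherwise. Since $\calF_s=\calF_{s\wedge r}$, it is enough to check commutation on $[r]$, where it reduces to pairwise independence. The martingale $f_s=\EE_s(\xi_1+\xi_2+\xi_3)-2\theta$ satisfies
\[
	f_{t_k}=\xi_k,\qquad f_{t_k\wedge t_l}=\theta\quad\text{for } k\neq l.
\]

Suppose that a martingale $(\tilde f_s)$ on a canonical filtration has the same joint distribution. Let $o$ denote the coordinates lying in all three sets $[t_k]$. Among the remaining coordinates, let $a$, $b$ and $c$ denote those in $[t_1]\cap[t_3]$, $[t_1]\cap[t_2]$ and $[t_2]\cap[t_3]$, respectively. Given $(o,a,b,c)$, the variables $\tilde f_{t_1},\tilde f_{t_2},\tilde f_{t_3}$ are independent. We fix a typical value of $o$ and denote their conditional expectations by $A(a,b)$, $B(b,c)$ and $C(a,c)$. By \eqref{eq:xi},
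\begin{equation}
	\label{eq:ABC}
	AB=BC=AC=ABC\quad\text{almost everywhere.}
\end{equation}
By the martingale property, integrating any of $A,B,C$ in either of its two variables gives $\theta$.

Let $\mathbf A,\mathbf B,\mathbf C$ be the Hilbert--Schmidt operators with these kernels. We integrate $AB=AC$ in $b$, $AC=BC$ in $a$, and $BC=AB$ in $c$, to get
\[
	\mathbf{AB}=\theta\mathbf C,\qquad\mathbf A^*\mathbf C=\theta\mathbf B,\qquad\mathbf{CB}^*=\theta\mathbf A.
\]
Hence $\mathbf{AA}^*\mathbf C=\theta^2\mathbf C$. Multiplying by $\mathbf B^*$ on the right, we obtain $\mathbf{AA}^*\mathbf A=\theta^2\mathbf A$. Thus $\theta^{-2}\mathbf{AA}^*$ is an orthogonal projection. On the other hand, \eqref{eq:ABC} gives $A^2B=AB$, and integration in $c$ yields $A^2=A$. The trace of the projection is therefore
\[
	\theta^{-2}\iint A^2=\theta^{-1}=\tfrac52.
\]
This is impossible, and Theorem \ref{thm:B} follows.

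\section{Approximation by finite filtrations}
In this section we prove Theorem \ref{thm:C}. For part (i), we first construct the approximation on $\tilde\Omega$, using $V_t$ only where $\calF_t$ has no atoms. We then eliminate the variables $V_t$ by the method of Dvoretzky, Wald and Wolfowitz \cite{DWW}. It rests on Lyapunov's theorem, which says that a non-atomic measure with values in $\RR^m$ has convex range.

\begin{lemma}
	\label{lem:pure}
	Let $\calA\subset\calF$ be a $\sigma$-field, and suppose that $\Gamma\in\calA$ contains no atom of $\calA$. Let $\Psi:\Omega\times[0,1]\to\RR^m$ be measurable and dominated by an integrable function of $\omega$. If $\Psi(\omega,v)$ does not depend on $v$ for $\omega\notin\Gamma$, then there is an $\calA$-measurable $\tau:\Omega\to[0,1]$ with
	\[
		\EE\Psi(\cdot,\tau(\cdot))=\int_0^1\EE\Psi(\cdot,v)\,{\rm d}v.
	\]
\end{lemma}
\begin{proof}
	The mean of a bounded $\RR^m$-valued function lies in the convex hull of its range. Thus $\int_0^1\EE[\ind{\Gamma}\Psi(\cdot,v)]\,{\rm d}v$ is a finite convex combination $\sum_k\theta_k\EE[\ind{\Gamma}\Psi(\cdot,v_k)]$. The vector measure $\nu(B)=(\EE[\ind{B}\Psi(\cdot,v_k)])_k$, defined for $B\in\calA$ with $B\subset\Gamma$, is non-atomic. Repeated use of Lyapunov's theorem gives a partition of $\Gamma$ into sets $B_k\in\calA$ with $\nu(B_k)=\theta_k\nu(\Gamma)$. We put $\tau=v_k$ on $B_k$, and $\tau=0$ outside $\Gamma$.
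\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(i)]
	By Lemmas \ref{lem:cover} and \ref{lem:sep}, we may assume that the filtration consists of separable $\sigma$-fields and satisfies \eqref{eq:M}. Let $Y_t$ and $U_t$ be as in the proof of Proposition \ref{prop:U}. Enumerate the atoms of the distribution of $Y_t$. Let $\kappa_t=k\geq1$ if $Y_t$ is the $k$th of them, and let $\kappa_t=0$ otherwise. The set $\Gamma_t=\{\kappa_t=0\}$ contains no atom of $\calF_t$. For $s\leq t$ the variable $Y_s$ is a function of $Y_t$, so $\Gamma_s\subset\Gamma_t$ almost surely. For $n\geq1$ we define the finitely valued variables
	\[
		\eta_t^n=
		\begin{cases}
			* & \text{if }\kappa_s>n\text{ for some } s\leq t,\\
			\big(\kappa_t,\ind{\Gamma_t}\lfloor2^nU_t\rfloor\big) & \text{otherwise,}
		\end{cases}
	\]
	and we put $\calH_t^n=\sigma(\eta_s^n:s\leq t)\subset\tF_t$.

	We claim that $(\calH_t^n:t\in T)$ satisfies \eqref{eq:M}. It is enough to check that the conditional distribution of $\eta_t^n$ given $\tF_t^\circ$ is constant on each atom $G$ of $\sigma(\eta_s^n:s<t)$. There are three cases.
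	\begin{enumerate}
	\item On $G$ we have $\eta_s^n=*$ for some $s<t$. Then $\eta_t^n=*$ on $G$.
	\item The first case does not occur, and $\kappa_s=0$ on $G$ for some $s<t$. Then $\eta_t^n=(0,\lfloor2^nU_t\rfloor)$ on $G$, and $U_t$ is independent of $\tF_t^\circ$.
	\item On $G$ we have $1\leq\kappa_s\leq n$ for all $s<t$. Then $Y_{<t}$ is constant on $G$. Hence $\eta_t^n$ is there a fixed function of $(Y_t,V_t)$, and the conditional distribution of this pair is constant on $G$.
	\end{enumerate}
	This proves the claim.

	The $\sigma$-fields $\calH_t^n$ increase with $n$, and together they generate $\sigma(\kappa_s,\ind{\Gamma_s}U_s:s\leq t)$. This $\sigma$-field contains $\calF_t$ by induction on $t$: outside $\Gamma_t$ the variable $Y_t$ is determined by $\kappa_t$, and on $\Gamma_t$ it is given by \eqref{eq:Y}. By the martingale convergence theorem we can fix $n$ and functions $h_t$ such that, writing $\eta_t=\eta_t^n$,
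	\begin{equation}
		\label{eq:app}
		\EE\big\|f_t-h_t(\eta_s:s\leq t)\big\|_X^p<(\varepsilon/2)^p,\qquad\text{for all } t\in T.
	\end{equation}

	By \eqref{eq:U}, $\eta_t$ is an everywhere defined Borel function of $(Y_s:s\leq t)$ and $V_t$, and it does not depend on $V_t$ outside $\Gamma_t$. Consider the finite vector whose entries are the indicators of all possible values of $(\eta_t:t\in T)$ and the integrands in \eqref{eq:app}. We apply Lemma \ref{lem:pure} to it successively for each $t\in T$, with $\calA=\calF_t$ and $\Gamma=\Gamma_t$, after integrating out the other remaining variables $V_s$. This replaces every $V_t$ by an $\calF_t$-measurable function and leaves the expectation of the vector unchanged.

	The resulting variables $\eta_t'$ on $\Omega$ are $\calF_t$-measurable, have the same joint distribution as $(\eta_t)$, and satisfy \eqref{eq:app}. Put $\calG_t=\sigma(\eta_s':s\leq t)$. This filtration satisfies \eqref{eq:M}, which depends only on the joint distribution. By Theorem \ref{thm:char} applied to the space of its atoms, it has a representation, so it satisfies $(F_4)$. Finally, $\EE(f_{N,M}\mid\calG_t)=\EE(f_t\mid\calG_t)$, and \eqref{eq:app} gives $\|f_t-\EE(f_t\mid\calG_t)\|_{L^p(X)}<\varepsilon$.
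\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
	Let $\lambda=(\lambda_1,\lambda_2,\ldots)$ be a sequence of independent fair bits. Let $x$ and $y$ be independent of each other and of $\lambda$, each taking the value $k\geq1$ with probability $q_k=3\cdot4^{-k}$. The filtration
	\[
		\calF_{0,0}=\sigma(\lambda),\quad\calF_{1,0}=\sigma(\lambda,x),\quad\calF_{0,1}=\sigma(\lambda,y),\quad\calF_{1,1}=\sigma(\lambda,x,y)
	\]
	satisfies $(F_4)$. Let $\xi$ and $\zeta$ be the integers with binary expansions $1\lambda_1\ldots\lambda_x$ and $1\lambda_1\ldots\lambda_y$. They are integrable, and they determine $x$ and $y$, respectively. We put
	\[
		f_{1,1}=\big(\xi\,q_y^{-1}\ind{\{y=x+1\}},\ \zeta\,q_x^{-1}\ind{\{x=y+1\}}\big),\qquad f_t=\EE_tf_{1,1}.
	\]
	The first coordinate of $f_{1,0}$ is $\xi$, and the second coordinate of $f_{0,1}$ is $\zeta$. In particular, $f_{1,1}$ is integrable.

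	Suppose that an $(F_4)$ filtration $(\calG_t)$ satisfies \eqref{eq:unif} and that $\calG_{0,0}$ has an atom $G$. Write $\PP_G=\PP(\,\cdot\mid G)$. Rounding to the nearest integer shows that $\xi$ is $\calG_{1,0}$-measurable and $\zeta$ is $\calG_{0,1}$-measurable. By $(F_4)$, they are independent under $\PP_G$, and on $G\cap\{x=k\}$ the first coordinate of $\EE(f_{1,1}\mid\calG_{1,0})$ equals $\xi\,\PP_G(y=k+1)/q_{k+1}$. Hence, by \eqref{eq:unif},
	\[
		\PP_G(x=k)>0\quad\Longrightarrow\quad\PP_G(y=k+1)\geq q_{k+1}/2.
	\]
	The same holds with $x$ and $y$ interchanged. Using the two implications alternately, we find arbitrarily large $k$ with $\PP_G(x=k)\geq q_k/2$ and $\PP_G(y=k+1)>0$.

	For such $k$, choose $m$ with $2^{k+1}\leq m<2^{k+2}$ and $\PP_G(\zeta=m)>0$. On $\{x=k,\zeta=m\}$ we have $\xi=\lfloor m/2\rfloor$. By independence, the same holds $\PP_G$-almost surely on $\{x=k\}$. Therefore
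	\[
		q_k/2\leq\PP_G\big(\xi=\lfloor m/2\rfloor\big)\leq2^{-k}q_k/\PP(G).
	\]
	For large $k$ this contradicts $\PP(G)>0$.
\end{proof}

\section{The Davis inequality in martingale $H^1$ spaces}
\label{sec:davis}
In this section we prove Theorem \ref{thm:D}. By monotone convergence, we may assume that $T=\{0,\ldots,N\}^d$ and $\calF=\calF_T$, provided that the constants do not depend on $N$. We identify a function $g$ with the martingale $g_t=\EE_tg$. For fixed $N$, both $\EE f^*$ and $\EE S(f)$ are continuous on $L^1$, so we may also assume that $f$ is bounded. It takes values in a Hilbert space $H$, which we regard as real.

Let $\calF_i^k$ be the $\sigma$-field $\calF_t$ with $t_k=i$ and all other coordinates equal to $N$. Let $\EE_i^k$ be the corresponding conditional expectation, with $\EE_{-1}^k=0$, and let $D_i^k=\EE_i^k-\EE_{i-1}^k$. All these operators commute, and
\[
	\EE_t=\prod_{k=1}^d\EE_{t_k}^k,\qquad\Delta_t=\prod_{k=1}^dD_{t_k}^k.
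\]
The operators $\Delta_t$ are mutually orthogonal projections on $L^2$ whose sum is the identity. Iterating Doob's inequality gives
\begin{equation}
	\label{eq:doob}
	\|g^*\|_2\leq2^d\|g\|_2.
\end{equation}
It is convenient to allow $d=0$. Then $T$ is a single point and $\EE_t=\Delta_t$ is the identity.

\subsection{Estimate of the square function}
For $1\leq k\leq d$ we define
\[
	R_kg=\Big(\sum_{i=1}^N\EE_{i-1}^k\Big[\big((D_i^kg)^*\big)^2\Big]\Big)^{\frac12}.
\]
These operators are sublinear. By \eqref{eq:doob} and orthogonality, $\|R_kg\|_2\leq2^d\|g\|_2$. For $K\geq1$, we say that $W\in L^2$ is \emph{$K$-admissible} if it is bounded below by a positive constant and
\[
	W^*\leq KW,\qquad R_kW\leq KW\quad\text{for } 1\leq k\leq d.
\]
Conditioning the first inequality on $\calF_t$, we get
\begin{equation}
	\label{eq:mono}
	W_s\leq KW_t,\qquad\text{for } s\leq t.
\end{equation}
The conditions involving $R_k$ will take the place of regularity of the filtration. Admissible majorants are provided by the iteration of Rubio de Francia \cite{RdF}.

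\begin{lemma}
	\label{lem:rdf}
	Let $K=(d+1)2^{d+1}$. If $g\in L^2$ is bounded below by a positive constant, then there is a $K$-admissible $W\geq g$ with $\|W\|_2\leq2\|g\|_2$.
\end{lemma}
\begin{proof}
	The operator $Rg=g^*+\sum_kR_kg$ is sublinear and has norm at most $K/2$ on $L^2$. It is continuous, because $|Rg-Rh|\leq R(g-h)$. Put $W=\sum_{n\geq0}K^{-n}R^ng$. Then $W\geq g$, $\|W\|_2\leq2\|g\|_2$, and $RW\leq\sum_{n\geq0}K^{-n}R^{n+1}g\leq KW$.
\end{proof}

The key step is the following Carleson embedding.

\begin{prop}
	\label{prop:carl}
	For all $d\geq0$ and $K\geq1$ there is $C(d,K)$ with the following property. If $W$ is $K$-admissible and $f$ is a bounded function with $|f_t|\leq W_t^2$ for all $t$, then for every real $z\in L^2$,
	\begin{equation}
		\label{eq:carl}
		\EE\sum_t\frac{|\Delta_tf|^2}{W_t^4}\,z_t^2\leq C(d,K)\|z\|_2^2.
	\end{equation}
\end{prop}

Before proving it, let us deduce the right-hand inequality in Theorem \ref{thm:D}. We apply Lemma \ref{lem:rdf} to $g=(f^*)^{1/2}+\varepsilon$. Since $|f_t|^{1/2}\leq W$, conditioning gives $|f_t|\leq W_t^2$. By the Cauchy--Schwarz inequality and \eqref{eq:carl} with $z=W$,
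\[
	\EE S(f)\leq\|W^*\|_2\Big(\EE\sum_t\frac{|\Delta_tf|^2}{W_t^2}\Big)^{\frac12}
	\leq KC(d,K)^{\frac12}\|W\|_2^2\leq4KC(d,K)^{\frac12}\|g\|_2^2.
\]
As $\varepsilon\to0$, $\|g\|_2^2$ tends to $\EE f^*$, which gives the inequality.

The proof of Proposition \ref{prop:carl} removes one parameter at a time. It uses a pointwise estimate in the spirit of Burkholder's method of special functions \cite{Bur}, and a one parameter embedding.

\begin{lemma}
	\label{lem:bell}
	Let $\Phi(x,z,a)=|x|^2z^2a^{-4}$ on $H\times\RR\times(0,\infty)$, and let $K\geq1$. If $P=(x,z,a)$ and $P'=(x',z',b)$ satisfy $a\leq Kb$, then
	\[
		\frac12\,\frac{|x'-x|^2z'^2}{b^4}\leq\Phi(P')-\Phi(P)-\nabla\Phi(P)(P'-P)
		+46K^5\Big(\frac{|x|^2}{a^4}+\frac{|x'|^2}{b^4}\Big)q^2,
	\]
	where $q=|z'-z|+|z|\,|b-a|/a$.
\end{lemma}
\begin{proof}
	Put $\delta=x'-x$, $\rho=z/a^2$ and $\rho'=z'/b^2$. Direct expansion gives
	\begin{equation}
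		\label{eq:exp}
		\Phi(P')-\Phi(P)-\nabla\Phi(P)(P'-P)=|\delta|^2\rho'^2+2\langle x,\delta\rangle(\rho'^2-\rho^2)+|x|^2r,
	\end{equation}
	where
	\[
		r=(z'-z)^2b^{-4}+z^2\big(b^{-4}-a^{-4}+4a^{-5}(b-a)\big)+2z(z'-z)(b^{-4}-a^{-4}).
	\]
	The first two terms of $r$ are non-negative, the second by convexity. Since $|b^{-4}-a^{-4}|\leq4K^5a^{-5}|b-a|$, we get $r\geq-2K^5a^{-4}q^2$. Next,
	\[
		|\rho'-\rho|\leq\frac{|z'-z|}{b^2}+\frac{|z|\,|b-a|(a+b)}{a^2b^2}\leq\frac{2Kq}{ab}.
	\]
	Using $\rho'^2-\rho^2=2\rho'(\rho'-\rho)-(\rho'-\rho)^2$ and $|\delta|\leq|x|+|x'|$, we obtain
	\begin{align*}
		\big|2\langle x,\delta\rangle(\rho'^2-\rho^2)\big|
		&\leq\tfrac12|\delta|^2\rho'^2+\big(10|x|^2+2|x||x'|\big)(\rho'-\rho)^2\\
		&\leq\tfrac12|\delta|^2\rho'^2+44K^4\Big(\frac{|x|^2}{a^4}+\frac{|x'|^2}{b^4}\Big)q^2.
	\end{align*}
	Inserting both estimates into \eqref{eq:exp} completes the proof.
\end{proof}

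\begin{lemma}
	\label{lem:emb}
	Let $d\geq1$, let $W$ be $K$-admissible, and put $w_i=\EE_i^dW$. If $0\leq m_0\leq\ldots\leq m_N$ and $m_i$ is $\calF_i^d$-measurable, then
	\[
		\EE\sum_{i=1}^Nm_{i-1}^2\,\frac{\big((D_i^dW)^*\big)^2}{w_{i-1}^2}\leq2K^3\,\EE m_N^2.
	\]
\end{lemma}
\begin{proof}
	Let $\sigma_0=0$ and $\sigma_i=\big(\sum_{l=1}^i\EE_{l-1}^d[((D_l^dW)^*)^2]\big)^{1/2}$. The left-hand side equals $\EE\sum_im_{i-1}^2\nu_i$, where $\nu_i=(\sigma_i^2-\sigma_{i-1}^2)/w_{i-1}^2$. The variable $\sigma_i$ is $\calF_{i-1}^d$-measurable and $\sigma_i\leq R_dW\leq KW$, hence $\sigma_i\leq Kw_{i-1}$. For $l<i$ we also have $w_l\leq Kw_{i-1}$ by \eqref{eq:mono}. Therefore
	\[
		\nu_i\leq\frac{2\sigma_i(\sigma_i-\sigma_{i-1})}{w_{i-1}^2}\leq2K^2\,\frac{\sigma_i-\sigma_{i-1}}{w_l}.
	\]
	Summing over $i>l$ gives $\sum_{i>l}\nu_i\leq2K^3W/w_l$, so $\EE_l^d\sum_{i>l}\nu_i\leq2K^3$. With $m_{-1}=0$, we conclude that
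	\[
		\EE\sum_{i=1}^Nm_{i-1}^2\nu_i=\sum_{l=0}^{N-1}\EE\Big[(m_l^2-m_{l-1}^2)\sum_{i>l}\nu_i\Big]\leq2K^3\,\EE m_N^2.\qedhere
	\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:carl}]
	For $d=0$ the statement holds with constant $1$. Let $d\geq1$, and assume it for $d-1$ parameters with constant $C'=C(d-1,K)$. The coefficients $|\Delta_tf|^2W_t^{-4}$ are bounded, so by density we may assume that $z$ is bounded. We write $t=(s,i)$ with $s\in\{0,\ldots,N\}^{d-1}$. Primes will refer to the commuting filtration $\calF_s'=\calF_{s,N}$.

	First we check that $w_i=\EE_i^dW$ is $K$-admissible for $(\calF_s')$. Its maximal function is $\max_sW_{s,i}\leq W^*$. For $k<d$ we have $\EE_s'D_l^kw_i=\EE_{s,i}D_l^kW$, and thus $R_k'w_i\leq R_kW$. Both $\max_sW_{s,i}$ and $R_k'w_i$ are $\calF_i^d$-measurable, since $\EE_{l-1}^k$ commutes with $\EE_i^d$. Both are at most $KW$, so by conditioning they are at most $Kw_i$.

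	Moreover, $|\EE_s'\EE_i^df|\leq(\EE_s'w_i)^2$. Setting
	\[
		x_{s,i}=\Delta_s'\EE_i^df,\qquad\mu_{s,i}=\frac{|x_{s,i}|^2}{W_{s,i}^4},
	\]
	we obtain from the inductive hypothesis that
	\begin{equation}
		\label{eq:ind}
		\EE\sum_s\mu_{s,i}(\EE_s'h)^2\leq C'\|h\|_2^2,\qquad\text{for all } h\in L^2\text{ and } 0\leq i\leq N.
	\end{equation}

	For fixed $s$, the sequence $P_i=(x_{s,i},z_{s,i},W_{s,i})$ is a martingale with respect to $(\calF_i^d)$. We have $\Delta_{s,0}f=x_{s,0}$, and $\Delta_{s,i}f=x_{s,i}-x_{s,i-1}$ for $i\geq1$. By \eqref{eq:mono}, Lemma \ref{lem:bell} applies to $P_{i-1}$ and $P_i$. The gradient $\nabla\Phi(P_{i-1})$ is bounded and $\calF_{i-1}^d$-measurable, so the linear term has mean zero. We sum over $i\geq1$ and note that $\Phi(P_0)$ is exactly the term of \eqref{eq:carl} with $t=(s,0)$. Summing also over $s$, we get
	\begin{equation}
		\label{eq:step}
		\frac12\,\EE\sum_t\frac{|\Delta_tf|^2}{W_t^4}\,z_t^2
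		\leq\EE\sum_s\mu_{s,N}z_{s,N}^2+46K^5\sum_{i=1}^N\EE\sum_s(\mu_{s,i-1}+\mu_{s,i})q_{s,i}^2,
	\end{equation}
	where
	\[
		q_{s,i}=|z_{s,i}-z_{s,i-1}|+\frac{|z_{s,i-1}|\,|W_{s,i}-W_{s,i-1}|}{W_{s,i-1}}.
	\]

	Let $m_i=(\EE_i^dz)^*$. This sequence is non-decreasing and adapted to $(\calF_i^d)$. The numerator in the last fraction is $\calF_s'$-measurable and at most $m_{i-1}(D_i^dW)^*$. By Jensen's inequality, $1/W_{s,i-1}\leq\EE_s'(1/w_{i-1})$. Consequently,
	\[
		q_{s,i}\leq\EE_s'h_i,\qquad\text{where}\quad h_i=|D_i^dz|+m_{i-1}\frac{(D_i^dW)^*}{w_{i-1}}.
	\]
	The function $h_i$ does not depend on $s$. By \eqref{eq:ind}, the right-hand side of \eqref{eq:step} is therefore at most
	\[
		C'\|z\|_2^2+92K^5C'\sum_{i=1}^N\|h_i\|_2^2.
	\]
	Finally, orthogonality, Lemma \ref{lem:emb} and \eqref{eq:doob} give $\sum_i\|h_i\|_2^2\leq(2+4^{d+1}K^3)\|z\|_2^2$, which completes the induction.
\end{proof}

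\subsection{Estimate of the maximal function}
It remains to prove the left-hand inequality in Theorem \ref{thm:D}, which for $d=2$ is due to Rzeszut \cite{Rz2}. We factor the martingale differences in the manner of Garsia \cite{Gar}, and we use the following lemma. Its proof is the level set decomposition familiar from the estimate of $f^*$ by the conditional square function, see \cite{Br2,We}.

\begin{lemma}
	\label{lem:para}
	Let $d\geq0$, let $z\in L^2$ be real, and put $z_t^-=\prod_k\EE_{t_k-1}^kz$. For any bounded $H$-valued functions $\alpha_t$, the function $h=\sum_tz_t^-\Delta_t\alpha_t$ satisfies
	\[
		\EE h^*\leq4^{d+1}\|z\|_2\Big(\sum_t\|\alpha_t\|_2^2\Big)^{\frac12}.
	\]
\end{lemma}
\begin{proof}
	For $n\in\ZZ$, let $G_{t,n}=\{2^n<|z_t^-|\leq2^{n+1}\}$ and $h^{(n)}=\sum_t\ind{G_{t,n}}z_t^-\Delta_t\alpha_t$. The summand with index $t$ lies in the range of $\Delta_t$. Hence the summands are orthogonal, and $\EE_sh^{(n)}$ is the partial sum over $t\leq s$. In particular, $(h^{(n)})^*$ vanishes outside $\{z^*>2^n\}$. By the Cauchy--Schwarz inequality and \eqref{eq:doob},
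	\[
		\EE(h^{(n)})^*\leq2^{d+n+1}\,\PP(z^*>2^n)^{\frac12}\Big(\sum_t\EE\big[\ind{G_{t,n}}|\Delta_t\alpha_t|^2\big]\Big)^{\frac12}.
	\]
	We sum over $n$ and apply the Cauchy--Schwarz inequality again. The lemma follows because the sets $G_{t,n}$ are disjoint for fixed $t$, and $\sum_n4^n\PP(z^*>2^n)\leq\frac43\|z^*\|_2^2$.
\end{proof}

Now put $W=S(f)^{1/2}+\varepsilon$ and $\alpha_t=\Delta_tf/W_t$. By Jensen's inequality, $W_t^{-2}\leq\EE_t(W^{-2})$, so
\begin{equation}
	\label{eq:alpha}
	\sum_t\|\alpha_t\|_2^2\leq\EE\big[S(f)^2W^{-2}\big]\leq\EE S(f).
\end{equation}
For $A\subset\{1,\ldots,d\}$ with complement $B$, we write $t=(r,s)$, where $r$ and $s$ are the coordinates in $A$ and $B$. We put
\[
	\Delta_r^A=\prod_{k\in A}D_{r_k}^k,\qquad\Delta_s^B=\prod_{k\in B}D_{s_k}^k,\qquad
	\EE_s^B=\prod_{k\in B}\EE_{s_k}^k,\qquad\EE_{s-}^B=\prod_{k\in B}\EE_{s_k-1}^k.
\]
Expanding $\EE_t=\prod_k(D_{t_k}^k+\EE_{t_k-1}^k)$ gives $W_t=\sum_A\EE_{s-}^B\Delta_r^AW$. Multiplication by $\EE_{s-}^B\Delta_r^AW$ commutes with $\Delta_s^B$, and therefore
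\[
	f=\sum_t\Delta_t(W_t\alpha_t)=\sum_A\sum_r\Delta_r^Ah^{A,r},\qquad\text{where}\quad
	h^{A,r}=\sum_s\big(\EE_{s-}^B\Delta_r^AW\big)\Delta_s^B\alpha_{r,s}.
\]
Each function $\EE_t\Delta_r^Ah^{A,r}$ is either zero or of the form $\Delta_r^A\EE_s^Bh^{A,r}$. Moreover, $\Delta_r^A$ is a signed sum of at most $2^d$ conditional expectations which do not depend on $s$. By Lemma \ref{lem:para}, applied to the parameters in $B$,
\[
	\EE\big(\Delta_r^Ah^{A,r}\big)^*\leq2^d\,\EE\max_s\big|\EE_s^Bh^{A,r}\big|
	\leq2^d4^{d+1}\|\Delta_r^AW\|_2\Big(\sum_s\|\alpha_{r,s}\|_2^2\Big)^{\frac12}.
\]
We sum over $r$, using the Cauchy--Schwarz inequality, orthogonality and \eqref{eq:alpha}, and then over $A$. This gives
\[
	\EE f^*\leq4^{2d+1}\|W\|_2\big(\EE S(f)\big)^{\frac12}.
\]
Letting $\varepsilon\to0$, we obtain $\EE f^*\leq4^{2d+1}\EE S(f)$, which completes the proof of Theorem \ref{thm:D}.

\end{document}
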